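\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{exa}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Definite signature conformal holonomy:\\ existence on all closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conformal holonomy groups of definite signature are classified, but little is known about the closed manifolds that carry them. This paper shows that the group $SO(n,1)$ imposes no topological restriction, provided one asks for only $n-2$ derivatives. Every closed connected manifold of dimension $n\geq 4$ is the union of two Poincar\'e--Einstein manifolds with the same conformal infinity. It therefore carries an almost Einstein conformal structure of class $C^{n-2,\alpha}$, and the restricted Tractor holonomy can be taken to be $SO_0(n,1)$. In odd dimensions, a splitting of the kind constructed here can have one more derivative only if the manifold is a double.
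\end{abstract}

\tableofcontents

\section{Introduction}

A Riemannian conformal structure on an $n$-manifold determines a Tractor bundle, with a metric of signature $(n+1,1)$ and a canonical connection \cite{BEG}. Armstrong \cite{Arm} and Leitner \cite{Lei} classified the holonomy algebras of this connection. Later work described the singular sets of holonomy reductions \cite{AL,CGH} and gave a Berger criterion in arbitrary signature \cite{Ber}.

The global question that goes with such a list is which closed manifolds realise it. Armstrong's proper indecomposable groups fall into three classes. The compact groups correspond to Einstein metrics of positive scalar curvature, and the semi-direct products to Ricci-flat metrics. The third class is the single group $SO(n,1)$, the stabiliser of a Tractor of positive length. The top component $\sigma$ of this Tractor may change sign along a hypersurface. Each side then carries a complete Einstein metric of negative scalar curvature, with the hypersurface as its conformal infinity.

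A conformal structure with a parallel Tractor is called \emph{almost Einstein}. Gover proposed this as a uniformisation condition, and asked whether every closed manifold admits such a structure \cite[Section 1]{Gov}. The familiar closed examples in which $\sigma$ changes sign are special. They are conformally flat, or doubles and collapsing sphere products \cite{GL}, or conformally K\"ahler \cite{DM}.

This paper answers Gover's question affirmatively in the class $C^{n-2,\alpha}$, for all $n\geq4$.

\begin{theo}[Existence]\label{main}
Let $M$ be a closed connected smooth manifold of dimension $n\geq4$. There are a smooth function $\sigma$ and a Riemannian metric $\bar g$ on $M$ such that:
\begin{itemize}
\item[-] $\sigma$ vanishes transversally along a connected hypersurface $\Sigma$, and the two sides $X_\pm=\{\pm\sigma\geq0\}$ are built from handles of index at most $n-2$;
\item[-] $\bar g$ is smooth off $\Sigma$, induces a smooth metric on $\Sigma$, and is of class $C^{n-2,\alpha}$ on $M$ for every $\alpha<1$;
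\item[-] $\sigma^{-2}\bar g$ is a Poincar\'e--Einstein metric on each of $X_\pm$;
\item[-] the Tractor holonomy group of $[\bar g]$ lies between $SO_0(n,1)$ and $O(n,1)$.
\end{itemize}
\end{theo}

There is no assumption on orientability, fundamental group or smooth structure. In odd dimensions, the exponent $n-2$ in this statement cannot be raised:

\begin{prop}\label{sharp}
Let $n\geq5$ be odd, and let $(M,\bar g,\sigma)$ have the first three properties above. If the conformal structure is of class $C^{n-1}$, then $X_+$ and $X_-$ are isometric and $M$ is homeomorphic to the double of $X_+$. In every odd dimension $n\geq5$ there are closed manifolds for which this is impossible.
\end{prop}

To prove Theorem \ref{main} one cuts $M$ in two and puts a Poincar\'e--Einstein metric on each half. The two conformal infinities are then unrelated. Perturbation theory \cite{GrL,Biq,Lee} moves each of them only a short distance, and there is no general existence theorem for a prescribed conformal infinity. The main work of the paper is to close this gap. Write
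\[
Y_+=S^1\times D^{n-1},\qquad Y_-=D^2\times S^{n-2},
\]
and write $\natural$ for the boundary connected sum.

\begin{theo}[Matching]\label{match}
Let $X_+$ and $X_-$ be nondegenerate Poincar\'e--Einstein manifolds of dimension $n\geq4$, with the same boundary $\Sigma$ and arbitrary conformal infinities. Then for some $N\geq1$ the manifolds $X_+\,\natural\,NY_+$ and $X_-\,\natural\,NY_-$ carry nondegenerate Poincar\'e--Einstein metrics with the same conformal infinity on $\Sigma\,\#\,N(S^1\times S^{n-2})$.
\end{theo}

Since $Y_+\cup Y_-=S^n$, these sums do not change the closed manifold $X_+\cup X_-$.

The proof rests on the fact that the interior of a Poincar\'e--Einstein manifold sees only a nonlinear average of a rapidly oscillating boundary metric. By adding correlated oscillations to the two boundary metrics, one can keep both averages fixed and bring the metrics pointwise closer by a definite amount. Finitely many such steps make the mismatch small. It is then removed by inserting many small copies of $S^1\times S^{n-2}$, filled by $Y_+$ on one side and by $Y_-$ on the other. The two fillings give different averages for the same boundary metric.

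Several ingredients come from earlier work. Boundary connected sums of Poincar\'e--Einstein metrics are due to Mazzeo and Pacard \cite{MP}, and the two fillings $Y_\pm$ to Hawking and Page \cite{HP}. Black holes were used as gluing models by Anderson \cite{And} and by Fine and Premoselli \cite{FP}. Poincar\'e--Einstein metrics with cusps are studied in \cite{And2,BR,LL}, and oscillating Dirichlet data for linear systems in \cite{GM}. Correcting an error by successive oscillations goes back to Nash \cite{Nash}. Correcting it by many small summands is the method of Taubes \cite{Tau}.

Section 2 sets up the analysis. Section 3 studies the black hole metrics and uses them to put Einstein metrics on handlebodies. Section 4 proves the matching theorem, and Section 5 deduces Theorem \ref{main}. An addendum proves Proposition \ref{sharp}.

\begin{rem}
Gover works with $C^\infty$ structures, and his question is not settled here in that category. Section 6 describes the condition that remains.
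\end{rem}

\section{Poincar\'e--Einstein Metrics: Theory}

\subsection{Definitions}

Throughout, $m=n-1\geq3$ and $\Ein(g)=\Ric(g)+mg$. Hyperbolic space $\HH^n$ is the half-space $\{(y,z):y\in\R^m,\ z>0\}$, with metric $g_{\HH}=z^{-2}(dz^2+dy^2)$. We fix a cut-off function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The space of trace-free symmetric $m\times m$ matrices is $S^2_0$.

Fix $\alpha\in(0,1)$. For a tensor $u$ on a complete manifold, $|u|_k(p)$ is its $C^{k,\alpha}$ norm on the unit ball about $p$, with H\"older quotients defined by parallel transport along geodesics. A \emph{weight} is a positive function $w$ with $\log w$ Lipschitz. In a sequence of weights the Lipschitz constants will be uniformly bounded. We put
\[
\|u\|_{k,w}=\sup\,|u|_k/w.
\]
Unless stated otherwise, $O(\cdot)$ refers to these norms, with $k=2$ for metrics and $k=0$ for curvature terms.

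Let $X$ be a compact connected $n$-manifold with boundary $\Sigma$, and $h$ a smooth metric on $\Sigma$. A smooth metric $g$ on the interior has \emph{conformal infinity} $[h]$ if, in some smooth collar $\Sigma\times[0,z_0)$,
\[
g=z^{-2}(dz^2+h)+O(z^{1/2}).
\]
This holds, with error $O(z)$, for any smoothly conformally compact metric whose sectional curvatures tend to $-1$. In particular, changing the representative $h$ only requires a change of collar, and contributes an error $O(z)$.

By \cite{FG} there is an even polynomial $h_z$ in $z$, of degree less than $m$ and with $h_0=h$, such that $g^h=z^{-2}(dz^2+h_z)$ satisfies $\Ein(g^h)=O(z^m)$.

\begin{defi}\label{PE}
The metric $g$ is \emph{Poincar\'e--Einstein} if $\Ein(g)=0$ and, for some $h$ and some collar, all covariant derivatives of $g-g^h$ are $O(z^\nu)$ for every $\nu<m$.
\end{defi}

\subsection{The linearised equation}

Let $P=\Delta_L+2m$ on symmetric two-tensors, where $\Delta_L$ is the Lichnerowicz Laplacian. If $\Ein(g)=0$, then $P=\nabla^*\nabla-2\mathring R$. A Poincar\'e--Einstein metric is \emph{nondegenerate} if $P$ has no $L^2$ kernel. Hyperbolic ones are nondegenerate \cite[Theorem A]{Lee}, and $P$ is positive on $\HH^n$. We need the following case of \cite[Theorem C, Proposition D]{Lee}.

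\begin{theo}[Lee]\label{lee}
Let $g$ be asymptotically hyperbolic, with a conformal compactification of class $C^{2,\alpha}$, and let $\lambda\geq0$. Then $P+\lambda$ is Fredholm of index zero
\begin{itemize}
\item[-] from $z^\nu C^{2,\alpha}$ to $z^\nu C^{0,\alpha}$, for $0<\nu<m$;
\item[-] from $z^\nu W^{2,p}$ to $z^\nu L^p$, for $1<p<\infty$ and $0<\nu+m/p<m$.
\end{itemize}
In each case its kernel is its $L^2$ kernel.
\end{theo}

Call a complete Einstein manifold with a weight $w$ a \emph{Liouville pair} if $Pu=0$ and $|u|\leq w$ imply $u=0$.

\begin{lemm}\label{liouville}
Let $X$ be nondegenerate. Suppose that near each boundary point, $w$ is bounded by a finite sum of multiples of functions
\[
z^a\,(z+\dist(y,S))^{-a'},\qquad a>0,\quad a'\geq0,\quad a'-a<\operatorname{codim}S,
\]
where $S$ is a submanifold of the boundary. Then $(X,w)$ is a Liouville pair. On $\HH^n$ the same holds for $P+\lambda$ with $\lambda\geq0$. The hypothesis holds on $\HH^n$ for finite sums of the functions
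\begin{equation}\label{halfweights}
z^a\quad(0<a<m),\qquad z^{1/4}(z+\dist(y,\Pi))^{-1/2}\quad(\Pi\subset\R^m\text{ a hyperplane}).
\end{equation}
\end{lemm}

\begin{proof}
Choose $p>1$ close to $1$ and $s>0$ small, so that $ap>s$ and $(a'-a)p+s<\operatorname{codim}S$ for all the terms. If $|u|\leq w$, then $\int|u|^pz^{-1-s}\,dy\,dz<\infty$. This says that $u\in z^\nu L^p$ with $\nu+m/p=s/p$. Elliptic regularity and Theorem \ref{lee} give $u=0$.

For (\ref{halfweights}) only the point at infinity needs checking. An inversion turns $z^a$ into $z^a(z^2+|y|^2)^{-a}$, which has $a'=2a$ and $S$ a point. An inversion centred on $\Pi$ multiplies the second function by a locally bounded factor.
\end{proof}

Uniform estimates will come from the usual blow-up argument. Given complete manifolds $(X_j,g_j)$ with weights $w_j$ and points $p_j$, a \emph{limit at $p_j$} is a subsequential pointed $C^{2,\alpha}_{\rm loc}$ limit of these manifolds, or of coverings of them, together with the limit of $w_j/w_j(p_j)$.

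\begin{lemm}\label{blowup}
Suppose $\|u_j\|_{2,w_j}\leq1$, $\|Pu_j\|_{0,w_j}\to0$ and $|u_j|_2(p_j)\geq\frac12w_j(p_j)$. Then no limit at $p_j$ is a Liouville pair. Hence, if every sequence of points has a limit which is a Liouville pair, there is a constant $C$ with
\[
\|u\|_{2,w_j}\leq C\|Pu\|_{0,w_j}
\]
for all large $j$ and all $u$ of finite norm.
\end{lemm}

\begin{proof}
A subsequence of $u_j/w_j(p_j)$ converges to a solution of $Pu=0$ bounded by the limit weight. The Schauder estimate near $p_j$ shows that this solution is not zero.
\end{proof}

\subsection{Perturbing approximate solutions}

The next lemma is standard \cite{GrL,Biq}, except that it uses two weights.

\begin{lemm}\label{perturb}
Let $g_j$ be metrics on $X_j$ with conformal infinities $[h_j]$. Let $w_j'\leq w_j$ be weights which, for each $j$, are comparable to $z^{1/4}$ near the boundary. Suppose that
\begin{enumerate}
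\item $\|u\|_{2,w_j}\leq C\|Pu\|_{0,w'_j}$ for all $u$ of finite norm, with $C$ independent of $j$;
\item $\|\Ein(g_j)\|_{0,w_j'}\to0$;
\item $\sup\,(1+|\mathrm{Rm}(g_j)|_0)\,w_j^2/w_j'\to0$.
\end{enumerate}
Then for large $j$ there is a nondegenerate Poincar\'e--Einstein metric $\tilde g_j$ on $X_j$ with $\sup|\tilde g_j-g_j|_2\to0$. It satisfies Definition \ref{PE} for any chosen representative of $[h_j]$.
\end{lemm}

\begin{proof}
First replace $g_j$ by $g_j+\chi(z/z_j)(g^{h_j}-g_j)$. The change is $O(z^{1/2})$ and is supported in $z\leq2z_j$, so the hypotheses persist if $z_j$ is small enough. Now drop the index $j$. The metric $g$ is smoothly conformally compact, and $\Ein(g)=O(z^m)$. By Theorem \ref{lee} and the first hypothesis, $P$ is invertible on $z^\nu C^{2,\alpha}$ for $0<\nu<m$.

Let $B_gu=\delta_gu+\frac12d\operatorname{tr}_gu$, and consider
\begin{equation}\label{gauge}
\Phi_g(u)=\Ein(g+u)+\delta^*_{g+u}B_gu=\Ein(g)+\tfrac12Pu+Q(u).
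\end{equation}
For small $u$ and $v$,
\[
|Q(u)-Q(v)|_0\leq C(1+|\mathrm{Rm}|_0)(|u|_2+|v|_2)\,|u-v|_2.
\]
So for large $j$ the map $u\mapsto-2P^{-1}(\Ein(g)+Q(u))$ is a contraction of the ball $\|u\|_{2,w}\leq1$. Its fixed point solves $\Phi_g(u)=0$.

The metric $g+u$ has negative Ricci curvature. By the Bianchi identity, the form $\omega=B_gu$ satisfies $\nabla^*\nabla\omega=\Ric(\omega)$ for this metric. As $\omega$ tends to zero at infinity, the maximum principle gives $\omega=0$. Thus $\Ein(g+u)=0$.

If $u=O(z^\nu)$, then $Pu=O(z^m+z^{2\nu})$. Iterating gives $u=O(z^\nu)$ for all $\nu<m$, and Schauder estimates give the same for all derivatives. Finally, $|(P_{g+u}-P_g)v|_0\leq C(1+|\mathrm{Rm}|_0)|u|_2|v|_2$. So the first hypothesis also holds for $g+u$, which is therefore nondegenerate.
\end{proof}

\section{Model Spaces: Black Holes}

\subsection{The models}

For $b\leq1$ put
\[
V_b(r)=r^2-b-(1-b)r^{2-m},\qquad c_b=2/V_b'(1).
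\]
Given a Riemannian manifold $(B^{m-1},\beta)$, consider
\begin{equation}\label{bh}
\frac{dr^2}{V_b}+c_b^2V_b\,d\theta^2+r^2\beta,\qquad r\geq1,\quad\theta\in\R/2\pi\mathbb Z.
\end{equation}
With $\sqrt{r-1}\,e^{i\theta}$ as coordinate on $\R^2$, this is a smooth metric on $\R^2\times B$, depending smoothly on $b$. It is smoothly conformally compact in the coordinate $1/r$.

Let $M_b$ be the space obtained when $B$ is the simply connected space form of curvature $-b$. Put $\mu=(1-b)r^{-m}$. The curvature operator of $M_b$ is diagonal. Its eigenvalues on the $(r,\theta)$ plane, on mixed planes and on planes tangent to $B$ are
\begin{equation}\label{curv}
-1+\tfrac12(m-1)(m-2)\mu,\qquad-1-\tfrac12(m-2)\mu,\qquad-1+\mu.
\end{equation}
So $M_b$ is Einstein, and $M_1=\HH^n$.

\begin{lemm}\label{stable}
For $0\leq b\leq1$, $(M_b,r^{1/2-m})$ is a Liouville pair.
\end{lemm}

\begin{proof}
By (\ref{curv}), the largest eigenvalue of $2\mathring R$ is $\kappa=2+(m+1)(m-2)\mu$. It is attained on the trace-free tensor which is scalar on each of the two factors. For $f=r^{1-m}$, the formula $\Delta f=r^{1-m}(r^{m-1}V_bf')'$ gives
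\[
-\frac{\Delta f}{f}-\kappa=(m-3)(1-\mu)+\frac{(m-1)b}{r^2}\geq0.
\]
Let $Pu=0$ with $|u|\leq r^{1/2-m}$. By Kato's inequality, $F=|u|/f$ satisfies $\Delta F+2\langle d\log f,dF\rangle\geq0$ wherever it is positive. Also $F\leq r^{-1/2}$. Suppose $u\neq0$. After translating by isometries of $B$ and passing to a limit, we may assume that $F$ attains a positive maximum. Then $F$ is constant, which contradicts its decay.
\end{proof}

\subsection{Handles}

The two halves of $M$ need Einstein metrics before they can be matched. We obtain them by letting $b$ vary slowly in (\ref{bh}). At $b=1$ the model is hyperbolic and can be glued to a given manifold near its boundary. Near $b=0$ it accepts any base, provided the base is scaled up enough.

\begin{prop}\label{handle}
Let $X$ carry a nondegenerate Poincar\'e--Einstein metric, and let $X'$ be obtained by attaching a handle of index between $1$ and $n-2$. Then $X'$ also carries one.
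\end{prop}

\begin{proof}
\emph{The approximate solution.} Let $S=S^l$ be the attaching sphere. Its codimension in $\Sigma$ is $q=m-l\geq2$. Make the framing orthonormal and use Fermi coordinates $y\in\R^q$, so that $h=h_S+dy^2+O(|y|)$. After scaling $h$, these are valid for $t=(z^2+|y|^2)^{1/2}<1$. Put
\[
\zeta=(z^2+y_1^2+y_2^2)^{1/2},\qquad r=\zeta/z,\qquad\omega=\zeta/t,
\]
and let $\theta$ be the angle in the $(y_1,y_2)$ plane. These are functions on the hemisphere $\HH^q$ with coordinates $(y,z)/t$, except for $\zeta$. With $g_N=t^{-2}(dt^2+h_S)$,
\begin{align}
z^{-2}(dz^2+dy^2+h_S)&=g_{\HH^q}+(r/\omega)^2g_N\label{warp}\\
&=\frac{dr^2}{r^2-1}+(r^2-1)\,d\theta^2+r^2\beta_0,\qquad\beta_0=g_{\HH^{q-2}}+\omega^{-2}g_N.\nonumber
\end{align}
Here $1/\omega$ is the hyperbolic cosine of the distance from the origin of $\HH^{q-2}$.

Let $N=D^{l+1}\cup(S\times[0,1))$. Extend $dt^2+h_S$ to a smooth metric $\bar g_N$ on $N$, and extend $t$ by zero. For large $L$, put $t_1=e^{-4L^2}$ and $t_2=e^{-L^2}$. Let $\hat t=t_1f(t/t_1)$, where $f\geq1$ is a fixed smooth function with $f(s)=1$ for $s\leq\frac12$ and $f(s)=s$ for $s\geq2$. Redefine $g_N=\hat t^{-2}\bar g_N$, and use this in $\beta_0$, which is now a metric on $B=N\times\HH^{q-2}$. Replacing the region $\{t<t_2\}$ of $X$ by the corresponding region of $N\times\HH^q$ produces $X'$.

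The metrics $\beta_0$ have uniformly bounded geometry. Their curvature is $-1+O(\omega^2)$ everywhere, and $-1+O(t^2)$ where $t\geq2t_1$. The function $\ell=\log(\hat t/(t_1\omega))\geq0$ has bounded derivatives of all positive orders. Put
\[
\varphi=L\,\chi(\ell/L^2),\qquad\beta=e^{2\varphi}\beta_0,\qquad b=e^{-2\varphi}.
\]
The derivatives of $\varphi$ are $O(1/L)$. At each point with $t\leq2t_2$, either $\varphi=L$, or $\ell\geq L^2$ and the curvature of $\beta_0$ is $-1+o(1)$. Hence, along any sequence of such points with $L\to\infty$, a subsequence of $(b,\beta)$ converges smoothly to a constant $b\in[0,1]$ and a metric of curvature $-b$.

Define $g_L$ on $\{t\leq t_2\}$ by (\ref{bh}), with this variable $b$. Where $\varphi=0$ it is the warped product in (\ref{warp}). In particular this holds near $t=t_2$, and wherever $\omega\leq\hat t$. Join $g_L$ to the given metric on $X$ using $\chi(t/t_2)$.

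\emph{The error.} Let
\[
x=r^{-1}\omega\,(\omega^2+\hat t^2)^{-1/2}
\]
for $t\leq\frac12$, and extend $x$ over the rest of $X$ as a fixed defining function. The metrics $x^2g_L$ have uniformly bounded geometry up to the boundary, along which $|dx|=1$. We claim that
\begin{equation}\label{herror}
|\Ein(g_L)|_0\leq e_L\,x,\qquad 0<e_L\to0.
\end{equation}
On $\{t\leq t_2\}$, the metrics $r^{-2}g_L$ subconverge smoothly, up to $1/r=0$, to the compactifications of the spaces $M_b$. As $|d(1/r)|=1$ on the boundary, the conformal transformation law for $\Ric$ gives $|\Ein(g_L)|_0=o(1)/r$. This proves (\ref{herror}) where $\omega\geq\hat t$. Where $\omega\leq\hat t$, the warped product has $\Ein(g_L)=\Ric(g_N)+l\,g_N$. Its norm is $O(\omega^2/r^2)=O(\hat t^2x^2)$. On $\{t_2\leq t\leq2t_2\}$ the error is $O(z)=O(t_2x)$, and elsewhere it is zero.

\emph{The linear estimate.} Take $w=w'=e_L^{1/4}(x^{m-1/2}+e_L^{1/2}x^{1/4})$. Up to a subsequence, any sequence of points behaves in one of three ways.
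\begin{itemize}
\item[-] If $x\to0$, the limit is $\HH^n$, with a combination of $z^{m-1/2}$ and $z^{1/4}$ as weight.
\item[-] If $x$ is bounded below and $t\to0$, the limit is some $M_b$. Its weight is at most $Cr^{1/2-m}$, since $x\leq1/r$.
\item[-] If $x$ and $t$ are both bounded below, the limit is $X$. Its weight is at most $C(z/\zeta)^{m-1/2}$ near $S$, and at most $Cz^{m-1/2}$ elsewhere.
\end{itemize}
These are Liouville pairs by Lemmas \ref{liouville} and \ref{stable}. So Lemmas \ref{blowup} and \ref{perturb} apply.
\end{proof}

\subsection{Bubbles}\label{bubbles}

For $b<0$, the space $M_b$ is a Poincar\'e--Einstein metric on $Y_-=D^2\times S^{m-1}$. Give it the weight $r^{1/2-m}$ and let $b\to0$. The only limits are $(M_0,r^{1/2-m})$ and $(\HH^n,z^{m-1/2})$. By Lemma \ref{blowup} and Theorem \ref{lee}, $M_b$ is nondegenerate for small $|b|$. Fix such a $b<0$, and call the metric $g_-$.

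The hyperbolic metric
\[
g_+=\frac{dr^2}{r^2-b}+c_b^2(r^2-b)\,d\theta^2+r^2\beta,\qquad r\geq0,
\]
on $Y_+=S^1\times D^m$ has the same conformal infinity, namely $[c_b^2d\theta^2+\beta]$. Identify the two geodesic collars for this representative. Integrating the equation for the geodesic defining function gives
\[
g_--g_+=\tfrac{1-b}{m}\,z^{m-2}\big(\beta-(m-1)c_b^2d\theta^2\big)+O(z^{m+1}).
\]

Fix a boundary point, and choose half-space coordinates for $g_+$ which send it to infinity. Put $t=(z^2+|y|^2)^{1/2}$. With that point removed, each $Y_\pm$ is the union of $\{t\geq1\}$ and a compact \emph{core}. On $\{t\geq1\}$,
\begin{equation}\label{far}
g_+=g_{\HH},\qquad g_-=g_{\HH}+G_T+O(z^mt^{-2m-1}).
\end{equation}
Here $T\in S^2_0$ is non-zero, and $G_T$ is the pull-back of $z^{m-2}T$ by inversion:
\[
G_T=z^{-2}(z/t^2)^m\,JTJ,
\]
where $J$ is the reflection in the hyperplane orthogonal to $(y,z)$. This is the boundary-to-bulk kernel of \cite{LT}. Extend $z$ over each core as a defining function.

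Consider the components of $JTJ$ along $\R^m$. Averaging them over the directions of $y$ gives
\[
\Big(1-\frac{4s}m+\frac{8s^2}{m(m+2)}\Big)T,\qquad s=|y|^2/t^2.
\]
The bracket is positive, since its discriminant is negative for $m>2$. Hence, for these components,
\begin{equation}\label{kernelmean}
\int_{\R^m}z^2G_T\,dy=c_0T,
\end{equation}
with $c_0>0$ independent of $z$.

To \emph{insert a bubble} of size $s<\frac1{10}$ at a point of $\R^m$, we proceed as follows. Move the picture above to that point by a rotation, a dilation by $s$ and a translation. Replace the half-ball of radius $s$ by the core. Outside the core, use the metric $g_{\HH}+\chi(4t)(g_\pm-g_{\HH})$, where $t$ is now the Euclidean distance to the point. Topologically this is a boundary connected sum with $Y_\pm$. The conformal infinity is the same for both signs. The error $\Ein$ vanishes for $Y_+$. For $Y_-$ it is $O(s^mz^m)$ and is supported in $\frac14\leq t\leq\frac12$.

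\section{Matching Theorem}

\subsection{Preparatory Results}

For a smooth metric $k$ on $\R^m$ and $E\in S^2_0$, put
\[
g_{k,E}=z^{-2}\big(dz^2+\chi(z)\,k+(1-\chi(z))\,e^E\big).
\]
When $k=dy^2$, we also allow $g_{k,E}$ to contain bubbles, centred at points at least $10$ apart. Let $\hat w=\min(z,1/z)^{1/2}$.

\begin{defi}
A \emph{$\gamma$-texture} is a smooth metric $g=g_{k,E}+u$ with $\Ein(g)=0$, such that $\|k-dy^2\|_{C^3}$, $|E|$, $\|u\|_{2,\hat w}$ and the sizes of the bubbles are all at most $\gamma$. We call $k$ its \emph{boundary metric} and $e^E$ its \emph{effective metric}.
\end{defi}

\subsubsection{Periodic textures}

Fix a lattice in $\R^m$ and a periodic set of bubble centres, possibly empty. In the next lemma all data are periodic.

\begin{lemm}\label{periodic}
Let $k$ be close to $dy^2$ in $C^3$, and let the bubble sizes $s_l$ be small. Then $\Phi_{g_{k,E}}(u)=0$ has a unique small solution $(u,E)$, and $g_{k,E}+u$ is Einstein. The solution depends smoothly on $k$ and continuously on the $s_l$, and
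\[
\|u\|_{2,\hat w}+|E|\leq C\big(\|k-dy^2\|_{C^3}+\max s_l^m\big).
\]
\end{lemm}

\begin{proof}
Work on the quotient by the lattice. The tensor $(1-\chi)z^{-2}E$ is trace-free and divergence-free. So, at $k=dy^2$ and $(u,E)=0$, the linearisation is
\[
(u,E)\mapsto\tfrac12P\big(u+(1-\chi)z^{-2}E\big).
\]
We show that it is invertible for the weight $\hat w$, uniformly in small $s_l$.

First use the weight $z^{1/2}$. As the sizes tend to zero, the limits are $\HH^n$ and $Y_\pm$, each with the weight $z^{1/2}$. These are Liouville pairs, so Lemma \ref{blowup} gives a uniform estimate for $P$. Next fix the sizes and $\lambda\geq0$. The same argument, applied to points leaving every compact set, bounds $\|u\|_{2,z^{1/2}}$ in terms of $\|(P+\lambda)u\|_{0,z^{1/2}}$ and the supremum of $|u|$ on a compact set. So $P+\lambda$ is semi-Fredholm for all $\lambda\geq0$. For large $\lambda$ it is invertible, by the maximum principle. Hence $P$ has index zero, and is uniformly invertible for this weight.

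Now let $\|f\|_{0,\hat w}\leq1$ and $v=P^{-1}f$. On $z\geq1$, let $v^\circ$ be the mean of $v$ over the torus. The torus has diameter $O(1/z)$, so $v-v^\circ=O(z^{-1/2})$. The components of $v^\circ$ in the frame $z\partial_z,z\partial_{y_l}$ satisfy the equations
\[
\big(-(z\partial_z)^2+m\,z\partial_z+c\big)v^\circ=f^\circ.
\]
Here $c=0$ on $S^2_0$, $c=m+1$ on the mixed components, and $c=2m$ on the two scalar components \cite[Section 2]{GrL}. The only indicial root in $[-\frac12,\frac12]$ is the root $0$ on $S^2_0$. Thus $v=z^{-2}E+O(z^{-1/2})$ for a unique $E\in S^2_0$, with uniform bounds. Schauder estimates control the derivatives, and the linearisation is uniformly invertible.

The inverse function theorem now gives the solution. It is Einstein by the argument in Lemma \ref{perturb}, because $u$ decays at both ends.
\end{proof}

To compute $E$ we use the following identity. For a periodic tensor $U$ on $\HH^n$, let $\bar U(z)\in S^2_0$ be the trace-free part of the mean of the components of $z^2U$ along $\R^m$. This vanishes for tensors $\delta^*\omega$. By (\ref{gauge}), the derivative $\Ein'$ of $\Ein$ at $g_{\HH}$ therefore satisfies
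\begin{equation}\label{mean}
\overline{\Ein'(U)}=-\tfrac12\big((z\partial_z)^2-m\,z\partial_z\big)\bar U.
\end{equation}
In particular, if $\Ein'(U)=0$ and $\bar U$ is bounded, then $\bar U$ is constant. Comparing $z=0$ with $z=\infty$ shows that, without bubbles, the derivative of $k\mapsto E$ at $dy^2$ is the trace-free part of the mean.

\subsubsection{One boundary, two effective metrics}

\begin{prop}\label{two}
For each $\gamma>0$ there is a neighbourhood of $0$ in $S^2_0$ with the following property. For every $E$ in it, there are two periodic $\gamma$-textures with $k=dy^2$ and with the same non-empty set of bubble centres, sizes and rotations. The first has bubbles $Y_+$ and effective metric $dy^2$. The second has bubbles $Y_-$ and effective metric $e^E$.
\end{prop}

\begin{proof}
With bubbles $Y_+$, the metric $g_{dy^2,0}$ is already hyperbolic. So only the second texture needs work.

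The rotations of $T$ span the irreducible representation $S^2_0$. Moreover, the cyclic permutations of the eigenvalues of any trace-free matrix sum to zero. We can thus choose rotations $T_1,\dots,T_N$ of $T$ which span $S^2_0$ and sum to zero. Place $N$ bubbles with these rotations in a torus of volume $V$. Choose linear forms $a_l$ on $S^2_0$ such that $(c_0/V)\sum a_l(F)T_l=F$. Let $F$ range over a closed ball about $0$ on which all $|a_l|\leq\frac12$, and take
\[
s_l^m=\eta\,(1+a_l(F)).
\]
For small $\eta>0$, Lemma \ref{periodic} gives a texture $g$ with effective metric $e^{E(\eta,F)}$.

We claim that $E(\eta,F)/\eta\to F$ uniformly as $\eta\to0$. Take any sequence $\eta\to0$ along which $F$ converges. By Lemma \ref{periodic} and (\ref{far}), a subsequence of $(g-g_{\HH})/\eta$ converges in $C^2_{\rm loc}$ to
\[
U=\sum_l(1+a_l(F))\,\chi(4t_l)\,G_{T_l}+(1-\chi(z))z^{-2}E_\infty+u_\infty.
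\]
Here the $l$-th term is centred at the $l$-th bubble, $E_\infty=\lim E/\eta$, and $|u_\infty|\leq C\hat w$. We have $\Ein'(U)=0$ and $\bar U(\infty)=E_\infty$. As $z\to0$, the integral (\ref{kernelmean}) concentrates at the centre, so
\[
\bar U(0)=(c_0/V)\sum(1+a_l(F))T_l=F.
\]
Hence $E_\infty=F$, which proves the claim. Now fix a small $\eta$. By Brouwer's theorem, the image of $F\mapsto E(\eta,F)$ contains a neighbourhood of $0$.
\end{proof}

\subsubsection{Laminates}

Let $\mathfrak a\subset\R^m$ be the space of vectors whose entries sum to zero. We also regard it as $\R^m$ modulo $(1,\dots,1)$. Fix a coordinate direction $e_a$. Each $v\in\mathfrak a$ is uniquely represented as $pe_a+\Gamma$, with $\Gamma\in\mathfrak a$ and $\Gamma_a=0$. Put
\[
k_v=e^{2p\cos y_a}\,dy_a^2+\sum_{l\neq a}e^{2\Gamma_l\cos y_a}\,dy_l^2.
\]

\begin{lemm}\label{laminate}
For small $v$ there is a $C|v|$-texture without bubbles whose boundary metric is $k_v$. Its effective metric is $\diag(e^{2H(v)})$, where $H(v)\in\mathfrak a$ is smooth in $v$ and
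\[
H(v)\equiv\big(\tfrac14p^2+c\,|\Gamma|^2\big)e_a+\tfrac12p\,\Gamma+O(|v|^3).
\]
The constant $c$ depends only on $m$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{periodic} with the lattice $2\pi\mathbb Z^m$. Uniqueness and the coordinate reflections show that $E$ is diagonal for all the metrics below.

First let $p=0$. Let $\phi=f(z)\cos y_a$ be the bounded harmonic function on $\HH^n$ with $f(0)=1$. Then $f=1+O(z)$ at zero, and $f$ decays exponentially. The warped product formulae show that
\[
\tilde g=z^{-2}\Big(dz^2+dy_a^2+\sum_{l\neq a}e^{2\Gamma_l\phi}\,dy_l^2\Big)\quad\text{satisfies}\quad\Ein(\tilde g)=-|\Gamma|^2d\phi^2.
\]
To first order in $\Gamma$, the difference $\tilde g-g_{k_\Gamma,0}$ is $2(f-\chi)\cos y_a\,z^{-2}\diag(\Gamma)$. This is trace-free and divergence-free. By uniqueness for the linearised equation, the texture $g$ agrees with $\tilde g$ to first order. The second-order term $U$ of $g-\tilde g$ therefore satisfies $\Ein'(U)=|\Gamma|^2d\phi^2$, and $\bar U$ is bounded with $\bar U(0)=0$. By (\ref{mean}), $\bar U(\infty)$ is a fixed multiple of the trace-free part of $|\Gamma|^2dy_a^2$. This gives the term $c|\Gamma|^2e_a$.

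For general $p$, let $\lambda=1+\frac14p^2+O(p^4)$ be the mean of $e^{p\cos y_a}$. Introduce the coordinate $y_a'=\lambda^{-1}\int_0^{y_a}e^{p\cos s}\,ds$. In this coordinate $k_v$ becomes
\[
k'=\lambda^2\,dy_a'^2+\sum_{l\neq a}e^{2\Gamma_l\cos y_a}\,dy_l^2.
\]
The mean of $\cos y_a$ with respect to $y_a'$ is $\frac12p+O(p^3)$. So $k'-k_\Gamma=O(|v|^2)$, and its mean is $2\diag(\frac14p^2e_a+\frac12p\Gamma)+O(|v|^3)$. Since the derivative of $k\mapsto E$ is the trace-free mean, the texture of $k'$ has the stated effective metric. Finally, pull this texture back by $y_a\mapsto y_a+\chi(z)(y_a'-y_a)$. Its boundary metric becomes $k_v$, and its effective metric is unchanged.
\end{proof}

Suppose two such laminates oscillate in phase, and their effective metrics differ by $\diag(e^{2A})$. The next lemma says that their boundary metrics can be closer than this at every point.

\begin{lemm}\label{gain}
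Let $A\in\mathfrak a$ be non-zero. There are a direction $e_a$ and arbitrarily small $v_\pm\in\mathfrak a$ such that
\[
\max_{s}\,\big|A+(v_--v_+)\cos s-H(v_-)+H(v_+)\big|<|A|.
\]
\end{lemm}

\begin{proof}
Let $A'$ be the orthogonal projection of $A$ onto $\{\Gamma\in\mathfrak a:\Gamma_a=0\}$. The quadratic part of $\langle A,H(v)\rangle$ is
\[
q(v)=A_a\big(\tfrac14p^2+c|\Gamma|^2\big)+\tfrac12p\,\langle A',\Gamma\rangle.
\]
We claim that $q$ has rank at least two for some $a$.

If $m\geq4$, choose $a$ with $A'\neq0$. When $cA_a\neq0$, the restriction of $q$ to $p=0$ has rank $m-2\geq2$. When $cA_a=0$, the restriction to the span of $e_a$ and $A'$ is nondegenerate.

If $m=3$, then $q$ is degenerate only when $|A'|^2=4cA_a^2$, that is, when $|A|^2=(4c+\frac32)A_a^2$. This cannot hold for all three values of $a$, since three non-zero real numbers of equal modulus do not sum to zero.

So the kernel of $q$ does not contain the hyperplane $A^\perp$. Hence there are $\xi\perp A$ and arbitrarily small $v_+$ with $\kappa=\langle A,dH_{v_+}(\xi)\rangle>0$. Put $v_-=v_++t\xi$. The square of the expression in the lemma is $|A|^2-2\kappa t+O(t^2)$, uniformly in $s$. Take $t>0$ small.
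\end{proof}

\subsection{Homogenisation}

We now place textures along the boundary of a nondegenerate Poincar\'e--Einstein manifold $(X,g)$. Let $h$ represent its conformal infinity, so that $g=z^{-2}(dz^2+h)+O(z)$ in a collar. Let $h_0$ be an auxiliary metric with $K^{-2}h_0\leq h\leq K^2h_0$.

For small $\eps$, choose a maximal $\eps^{1/3}$-separated set $p_1,p_2,\dots$ in $(\Sigma,h_0)$. Let $B_i$ be the open ball of radius $\eps^{1/3}$ about $p_i$, and put
\[
U_i=B_i\setminus\bigcup_{i'<i}\overline{B_{i'}},\qquad Z=\bigcup_i\partial B_i,\qquad\rho=\dist_{h_0}(\,\cdot\,,Z).
\]
The sets $U_i$ are disjoint and cover $\Sigma\setminus Z$. The number of spheres $\partial B_i$ meeting any ball of radius $\eps^{1/3}$ is bounded in terms of $m$.

\begin{defi}
A \emph{$\gamma$-pattern at scale $\eps$} consists of such a set of points, together with:
\begin{enumerate}
\item for each $i$, a $\gamma$-texture $g_{k_i,E_i}+u_i$;
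\item for each $i$, a chart $y$, linear in the $h_0$-normal coordinates at $p_i$, in which $h(p_i)=\eps^2e^{E_i}$;
\item a smooth metric $h'$ on $\Sigma$, equal to $\eps^2k_i$ on $U_i\cap\{\rho\geq2\eps\}$, with $\eps^l|\nabla^l(h'-h)|_h\leq\gamma$ for $0\leq l\leq3$.
\end{enumerate}
\end{defi}

Transfer the $i$-th texture to the collar by the coordinates $(y,z/\eps)$. Insert into $X$ those of its bubbles which are centred in $U_i\cap\{\rho\geq10K\eps\}$. This gives a manifold $X'$. Its boundary has a conformal structure, formed from $h'$ and the bubbles, which we call $[h']$.

\begin{theo}\label{homog}
There is a constant $\gamma>0$, depending only on $n$ and $K$, with the following property. Let $(X,g,h,h_0)$ be as above, and let $\eps$ be small enough in terms of these data. Then for every $\gamma$-pattern at scale $\eps$, the manifold $X'$ carries a nondegenerate Poincar\'e--Einstein metric with conformal infinity $[h']$. If a bubble $Y_-$ is inserted, the Weyl operator of this metric is invertible on $\Lambda^2$ at some point.
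\end{theo}

The theorem will be applied repeatedly, so it is essential that $\gamma$ does not depend on $X$. The reason is that errors of size $\gamma$ occur only near $Z$, and their effect on the interior disappears as $\eps\to0$.

\begin{proof}
Constants $C$ depend only on $n$ and $K$. Constants $C_X$ may also depend on $(X,g,h,h_0)$. We extend $z$ as a small constant beyond a thin collar, and we extend $\rho$ over the cores of the bubbles without enlarging its range on them.

\emph{The approximate solution.} Choose cut-off functions $\chi_i$ with derivatives bounded by $C$, as follows. They are constant on the half-ball occupied by each bubble. They equal $1$ where $y\in U_i$ and $\rho\geq40K(\eps+z)$. They vanish unless $y\in U_i$ and $\rho\geq20K(\eps+z)$. Insert the bubbles into
\[
\chi(z/\eps)\,z^{-2}(dz^2+h')+(1-\chi(z/\eps))\,g,
\]
and add $\sum\chi_iu_i$. The result $g_\eps$ has conformal infinity $[h']$, and equals $g$ for $z\geq\eps^{1/3}$.

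Put $\tau=\eps+\max(z,\rho)$, and define
\[
w=z^{1/4}\big(\gamma^{1/2}\eps^{1/4}\tau^{-1/2}+\eps^{1/24}\big),\qquad
w'=z^{1/4}\big(\gamma^{1/2}\eps^{1/4}\tau^{-1/2}+\eps^{1/16}\big).
\]

\emph{The error.} Consider a point with $\chi_i=1$ on the unit ball about it. There $g_\eps$ differs from the $i$-th texture by
\[
(1-\chi(z/\eps))\big(g-z^{-2}(dz^2+h(p_i))\big).
\]
This has size $C_X\eps^{1/3}$ and is supported in $z\geq\eps$. So $|\Ein(g_\eps)|_0\leq C_X\eps^{1/12}z^{1/4}$ at such points.

At all other points $\tau\leq C(\eps+z)$. The definitions of a texture and of a pattern give, for small $\eps$,
\[
|\Ein(g_\eps)|_0\leq C\gamma\min(z/\eps,\eps/z)^{1/2}\leq C\gamma\,z^{1/4}\eps^{1/4}\tau^{-1/2}.
\]
Since $z^{1/4}\eps^{1/4}\tau^{-1/2}\leq1$, we obtain
\begin{equation}\label{small}
\|\Ein(g_\eps)\|_{0,w'}\leq C\gamma^{1/2}+C_X\eps^{1/48},\qquad w^2/w'\leq2(\gamma^{1/2}+\eps^{1/48}).
\end{equation}

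\emph{The interior.} Fix $(X,g,h,h_0)$, $\gamma$ and a compact set $\Omega$ in the interior of $X$. We claim that, for all small $\eps$ and all patterns,
\begin{equation}\label{interior}
\|u\|_{2,w}\leq1\ \text{ and }\ \|Pu\|_{0,w'}\leq1\quad\Longrightarrow\quad|u|_2\leq\tfrac14w\ \text{ on }\Omega.
\end{equation}
On compact sets, $\eps^{-1/24}w\to z^{1/4}$ and $\eps^{-1/24}w'\to0$. So any limit of $\eps^{-1/24}u$ solves $Pu=0$ on $X$ and is bounded by $z^{1/4}$. It vanishes because $X$ is nondegenerate, and Schauder estimates give (\ref{interior}). Note also that $w^2/w'\to0$ on $\Omega$.

\emph{Conclusion.} Suppose the theorem fails for each $\gamma_j=1/j$. Then there are manifolds $X_j$, each with failing $\gamma_j$-patterns at arbitrarily small scales. Choose $\Omega_j\subset X_j$ so large that, on balls of radius $j$ centred outside $\Omega_j$, the metric is $1/j$-close to $g_{\HH}$ in rescaled collar coordinates. Then choose a failing pattern at a scale $\eps_j\to0$ so small that (\ref{interior}) holds on $\Omega_j$. By (\ref{small}), we can also arrange the second and third hypotheses of Lemma \ref{perturb}. For the third we use that the curvature is uniformly bounded outside $\Omega_j$.

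If the first hypothesis fails, then along a subsequence there are $u_j$ and points $x_j$ with
\[
\|u_j\|_{2,w}=1,\qquad\|Pu_j\|_{0,w'}\to0,\qquad|u_j|_2(x_j)\geq\tfrac12w(x_j).
\]
By (\ref{interior}), $x_j\notin\Omega_j$. As $\gamma_j\to0$, the limit space at $x_j$ is $\HH^n$, $Y_+$ or $Y_-$. After passing to a subsequence, the limit weight is found as follows.
\begin{itemize}
\item[-] Suppose $\tau/z\to\infty$ at $x_j$. This includes the limits $Y_\pm$. Then $\tau/\tau(x_j)\to1$ locally uniformly, and the weight is a multiple of $z^{1/4}$.
\item[-] Suppose $z(x_j)\geq\eps_j^{2/5}$. Then $\eps^{1/4}\tau^{-1/2}=O(\eps^{1/20})$ locally, which is negligible beside $\eps^{1/24}$. The weight is again a multiple of $z^{1/4}$.
\item[-] Otherwise $\tau/z$ is bounded at $x_j$, and $z(x_j)=o(\eps_j^{1/3})$. After rescaling by $z(x_j)$, the set $Z$ converges to a finite union of hyperplanes $\Pi$. The weight is at most a multiple of $z^{1/4}\big(1+\sum_\Pi(z+\dist(y,\Pi))^{-1/2}\big)$.
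\end{itemize}
Each limit is a Liouville pair by Lemma \ref{liouville}, which contradicts Lemma \ref{blowup}.

So Lemma \ref{perturb} produces the required metrics for large $j$. On any bubble $Y_-$ they converge to $g_-$, whose Weyl operator is invertible by (\ref{curv}). This contradicts the choice of the patterns.
\end{proof}

\subsection{Matching the conformal infinities}

We now prove Theorem \ref{match}. Represent the two conformal infinities by metrics $h_\pm$ with the same volume density. At each point, $h_-=\diag(e^{2A})$ in some $h_+$-orthonormal basis, with $A\in\mathfrak a$. We call $|A|$ the \emph{mismatch}. It depends only on the two conformal classes.

Let $D_0$ be the maximum of the initial mismatch. Put $K=e^{D_0}$, and let $\gamma$ be given by Theorem \ref{homog}. The mismatch will never exceed $D_0$. So at every stage we may apply that theorem to both sides, with this $\gamma$, with $h_0=h_+$, and with the same sets $U_i$. Let $\psi_i$ be cut-off functions supported in $U_i$ and equal to $1$ on $U_i\cap\{\rho\geq\eps\}$, with $l$-th derivatives $O(\eps^{-l})$.

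\subsubsection{Small mismatch}

\begin{lemm}\label{last}
There is a constant $D_*>0$, depending only on $n$ and $K$, such that Theorem \ref{match} holds when the mismatch is at most $D_*$. The metric on $X_-\,\natural\,NY_-$ then has invertible Weyl operator at some point.
\end{lemm}

\begin{proof}
Choose charts in which $h_+(p_i)=\eps^2dy^2$. Then $h_-(p_i)=\eps^2e^{E_i}$, with $E_i\in S^2_0$ and $|E_i|\leq2D_*$. If $D_*$ is small, Proposition \ref{two} gives a pair of $\gamma$-textures for each $E_i$. On both sides use
\[
h'=h_++\sum\psi_i\,(\eps^2dy^2-h_+).
\]
In the scaled $C^3$ norm, $h'$ is within $o(1)$ of $h_+$ and within $CD_*+o(1)$ of $h_-$. So for small $D_*$ and $\eps$ we have a $\gamma$-pattern on each side. The bubbles have the same centres, sizes and rotations, so the two boundary conformal structures are identical. At least one bubble is inserted, because $U_1$ is a whole ball. Now apply Theorem \ref{homog}.
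\end{proof}

\subsubsection{Large mismatch}

\begin{lemm}\label{step}
There is a constant $c_1>0$, depending only on $n$ and $K$, with the following property. Suppose the maximum $D$ of the mismatch lies in $[D_*,D_0]$. Then the same manifolds $X_\pm$ carry nondegenerate Poincar\'e--Einstein metrics whose mismatch is at most $D-c_1$.
\end{lemm}

\begin{proof}
Let $\eta\leq D_*/2$ be a small number, to be fixed in terms of $n$ and $K$. The inequality of Lemma \ref{gain} is open in $A$. By compactness there is $c_1\in(0,\eta]$ such that, for each $A$ with $D_*/2\leq|A|\leq D_0$, some $a$ and some $|v_\pm|\leq\eta$ give
\begin{equation}\label{reduce}
\max_s\big|A+(v_--v_+)\cos s-H(v_-)+H(v_+)\big|\leq|A|-c_1.
\end{equation}

At $p_i$, take normal coordinates which diagonalise both $h_\pm(p_i)$, and let $A$ be the resulting vector. Choose $a$ and $v_\pm$ as in (\ref{reduce}), or take $v_\pm=0$ if $|A|<D_*/2$. Use the textures of Lemma \ref{laminate}. Rescale the individual coordinates to get charts $y^\pm$ in which $h_\pm(p_i)=\eps^2\diag(e^{2H(v_\pm)})$.

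The ratio $y_a^-/y_a^+$ is a constant between $1/2K$ and $2K$. Dilate the second texture by this ratio, so that both boundary metrics oscillate as $\cos y_a^+$. This does not change its effective metric, and it remains a $C\eta$-texture. The mismatch of the two boundary metrics $\eps^2k_{i,\pm}$ is now exactly the expression in (\ref{reduce}), with $s=y_a^+$. In every patch it is at most $D-c_1$.

Put
\[
h'_\pm=h_\pm+\sum\psi_i\,(\eps^2k_{i,\pm}-h_\pm).
\]
For small $\eps$, these are within $C\eta$ of $h_\pm$ in the scaled $C^3$ norm. Their mismatch is at most $D-c_1$ on $\{\rho\geq\eps\}$, and at most $D+C_1\eta$ everywhere, with $C_1=C_1(n,K)$.

It remains to correct the mismatch near $Z$. Let $\psi$ be a cut-off function at scale $\eps$, equal to $1$ on $\{\rho\leq\eps\}$ and supported in $\{\rho<2\eps\}$. Put $\lambda=(C_1+1)\eta/D_*$, and replace $h'_-$ by
\[
h_+'\big((h_+')^{-1}h_-'\big)^{1-\lambda\psi}.
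\]
This multiplies the mismatch by $1-\lambda\psi$. Since $(1-\lambda)(D+C_1\eta)\leq D-\eta$, the mismatch is now at most $D-c_1$ everywhere. The change in $h'_-$ is at most $C\lambda$ in the scaled $C^3$ norm.

Fix $\eta$ so small that $\lambda<1$ and that we have a $\gamma$-pattern on each side. There are no bubbles, so Theorem \ref{homog} gives the required metrics on $X_\pm$ themselves.
\end{proof}

After finitely many applications of Lemma \ref{step}, the mismatch is at most $D_*$. Lemma \ref{last} then completes the proof of Theorem \ref{match}.

\section{Closed Manifolds: Tractor Holonomy}

We now prove Theorem \ref{main}.

Take a handle decomposition of $M$, ordered by index, with one $0$-handle and one $n$-handle. Let $X_+$ be the union of the handles of index at most $2$, and $X_-$ the union of the others. Turned upside down, $X_-$ has handles of index at most $n-3$. Start each half from the hyperbolic ball. Since $n\geq4$, Proposition \ref{handle} gives nondegenerate Poincar\'e--Einstein metrics on both.

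Apply Theorem \ref{match}, and rename the resulting manifolds $X_\pm$ and their boundary $\Sigma$. The sums are taken along the same discs on both sides, and $Y_+\cup Y_-$ is the standard sphere. So $X_+\cup X_-$ is still diffeomorphic to $M$. Both halves have handles of index at most $n-2$. Dually, they are obtained from $\Sigma$ by attaching cells of dimension at least two. Hence $\Sigma$ is connected, and $\pi_1(\Sigma)\to\pi_1(X_\pm)$ is onto.

By Lemma \ref{perturb}, the two metrics satisfy Definition \ref{PE} for the same $h$. Glue the halves using the corresponding collars. Let $\sigma$ be a smooth function which equals $\pm z$ near $\Sigma$ and has no other zeros. Let $\bar g$ be $\sigma^2$ times the Einstein metric on each side. The polynomial $h_z$ is even, so near $\Sigma$
\[
\bar g=d\sigma^2+h_\sigma+e,
\]
where the first two terms are smooth. The coordinate components of $e$ satisfy $|\partial^le|\leq C_{l,\nu}|\sigma|^{\nu-l}$ for all $l$ and all $\nu<n-1$. Therefore $\bar g$ is of class $C^{n-2,\alpha}$ for every $\alpha<1$. Only the holonomy remains to be found.

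Let $\mathsf P$ be the Schouten tensor, with the sign convention of \cite{BEG,Gov}. The Tractor connection is
\[
\overrightarrow\nabla_a(f,\mu_b,f')=\big(\nabla_af-\mu_a,\ \ \nabla_a\mu_b+\bar g_{ab}f'+\mathsf P_{ab}f,\ \ \nabla_af'-\mathsf P_{ab}\mu^b\big).
\]
Its coefficients are continuous, because $n-2\geq2$. So parallel transport along piecewise smooth paths, and hence the holonomy group, are defined as usual.

\begin{lemm}
The holonomy group is contained in $O(n,1)$.
\end{lemm}

\begin{proof}
The Tractor $I=\big(\sigma,\,d\sigma,\,-\frac1n(\nabla^a\nabla_a\sigma+\mathsf P^a{}_a\sigma)\big)$ is continuous on $M$. Off $\Sigma$ it is parallel and has length one, since $\sigma^{-2}\bar g$ has Ricci curvature $-(n-1)$ there \cite{BEG,Gov}. The equation $\overrightarrow\nabla I=0$ shows that the first derivatives of $I$ extend continuously across $\Sigma$. So $I$ is $C^1$ and parallel on $M$.
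\end{proof}

\begin{lemm}
The holonomy group contains $SO_0(n,1)$.
\end{lemm}

\begin{proof}
Work in the interior of $X_-$, in the splitting given by the Einstein metric $g$. There $\mathsf P=-\frac12g$, and the Tractor curvature is the Weyl tensor acting on the middle component. By Lemma \ref{last}, the Weyl operator is invertible on some open set. At each point of that set, the holonomy algebra of the interior of $X_-$ contains the $\mathfrak{so}(n)$ of the middle component.

This is a maximal subalgebra of $\mathfrak{so}(n,1)$. If it were the whole holonomy algebra, its fixed plane $\{(f,0,f')\}$ would be parallel on the open set. But $\overrightarrow\nabla_a(1,0,0)=(0,-\frac12g_{ab},0)$ does not lie in that plane.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{exa}
The manifolds $T^4\#T^4$ and $\#\,k\,\mathbb{CP}^2$ for $k\geq5$ violate the Hitchin--Thorpe inequality, so they have no Einstein metric \cite{Bes}. Each nevertheless has a $C^{2,\alpha}$ conformal structure with restricted holonomy $SO_0(4,1)$. So does every smooth structure on every closed four-manifold.
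\end{exa}

\section{Addendum: Higher Regularity}

Let $(M,\bar g,\sigma)$ have the first three properties of Theorem \ref{main}. By \cite{CDLS}, after a $C^1$ change of collar, each of the two Einstein metrics has the polyhomogeneous form
\begin{equation}\label{FGfull}
z^{-2}\big(dz^2+h_z+z^m\log z\;\mathcal O+z^mF_\pm+\cdots\big).
\end{equation}
The trace-free tensor $\mathcal O$ vanishes for odd $m$. Both $\mathcal O$ and the trace of $F_\pm$ are determined by $h$ \cite{FG}.

\begin{proof}[Proof of Proposition \ref{sharp}]
Here $m$ is even. Gluing the collars (\ref{FGfull}) gives a metric $d\sigma^2+h_\sigma+e$ of class $C^{m-1,\alpha}$ near $\Sigma$, where now $\sigma=\pm z$ in these collars. It is related to a $C^m$ representative of the conformal structure by a bi-Lipschitz conformal map. Such a map between $C^{m-1,\alpha}$ metrics is of class $C^{m,\alpha}$ \cite{LS}. So the Weyl tensor $W$ of $d\sigma^2+h_\sigma+e$ is of class $C^{m-2}$.

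Modulo terms of class $C^{m-2}$, the component $W(\partial_\sigma,\cdot\,,\partial_\sigma,\cdot)$ is a non-zero multiple of the trace-free part of $\partial_\sigma^2e$. It follows that $\mathcal O=0$ and $F_+=F_-$.

Biquard's unique continuation theorem \cite{Biq2} states that two Poincar\'e--Einstein metrics with the same $h$ and the same $F$ are isometric near the boundary, by a map which is the identity on the boundary. Einstein metrics are real analytic \cite{Bes}, and ours are complete. So this isometry continues along every path in the interior of $X_+$ \cite[Chapter VI]{KN}. The continuation is single-valued, because $\pi_1(\Sigma)\to\pi_1(X_+)$ is onto. The same applies to its inverse. Thus $X_+$ is isometric to $X_-$ relative to $\Sigma$, and $M$ is homeomorphic to the double of $X_+$.

The Stiefel--Whitney numbers of a double vanish. Those of $(SU(3)/SO(3))\times\mathbb{RP}^{n-5}$ do not all vanish when $n\geq5$ is odd.
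\end{proof}

For even $n$, the same computation shows that one more derivative requires $F_++F_-=0$. This condition does not lead to an isometry between the halves by the argument above, but the construction of this paper gives no control over $F_++F_-$. Whether every closed even-dimensional manifold has a smooth almost Einstein structure is left open.

\end{document}
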